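# Gluing progenerators: Grothendieck's question on Brauer groups and the resolution property for stacks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Brauer group equals the cohomological Brauer group for every regular noetherian scheme, and for every quasi-compact quasi-separated scheme with the resolution property. This answers Grothendieck's question for all smooth varieties. We also prove that every separated Deligne–Mumford stack of finite type over a field with quasi-projective coarse space is a quotient stack, with no hypothesis on its singularities or on the characteristic. Both results come from a gluing theorem in the Morita theory of non-commutative noetherian schemes.

## 1. Introduction

Burban and Drozd [BD] study the categories $\operatorname{Qcoh}(X,\mathcal A)$, where $\mathcal A$ is a coherent algebra on a noetherian scheme $X$. For central algebras on separated schemes, they show that every equivalence of such categories comes from an isomorphism of schemes and a local progenerator. This is a uniqueness theorem. The corresponding existence problem is:

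> If a category has the form $\operatorname{Qcoh}(X,\mathcal A)$ locally on $X$, does it have this form globally?

For sheaves twisted by a torsion class, this is Grothendieck's question on the Brauer group. For sheaves on a separated Deligne–Mumford stack, it is essentially the question of whether the stack is a global quotient. We solve the problem when $X$ has the *resolution property*, meaning that every quasi-coherent sheaf of finite type is a quotient of a vector bundle.

### Brauer groups

For a quasi-compact scheme $X$, the group $\operatorname{Br}(X)$ of classes of Azumaya algebras is a subgroup of $\operatorname{Br}'(X)=H^2(X,\mathbb G_m)_{\rm tors}$. Grothendieck [Gr] asked whether they are equal. The main general results were the following. Equality holds:

- for regular schemes of dimension at most two [Gr];
- for affine schemes and separated unions of two affine schemes (Gabber [Ga]);
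- for schemes with an ample line bundle (Gabber; see de Jong [dJ]);
- for separated surfaces (Schröer [Sc], Mathur [Ma1]).

It fails for a non-separated normal surface [EHKV]. The question was open even for smooth separated threefolds over $\mathbb C$; see the introductions of [Ma1], [Sh] and [BHM].

**Theorem A.** *We have $\operatorname{Br}(X)=\operatorname{Br}'(X)$ in each of the following cases.*

1. *$X$ is a quasi-compact quasi-separated scheme with the resolution property, for instance a scheme with an ample family of line bundles.*
2. *$X$ is a regular noetherian scheme, separated or not.*

### Quotient stacks

Edidin, Hassett, Kresch and Vistoli [EHKV] asked which stacks are global quotients. Whether every separated Deligne–Mumford stack is one is recorded as open in [AHL, Question 2.1]. The main known cases are:

- smooth stacks with generically trivial stabilizer [EHKV], [To];
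- smooth stacks with quasi-projective coarse space ([KV] with Gabber's theorem, and [BHM] in the wild case);
- normal tame stacks of dimension two [Ma2].

**Theorem B.** *Let $X$ be a noetherian scheme of finite dimension with the resolution property. Let $\pi:\mathcal X\to X$ be a proper quasi-finite morphism of algebraic stacks with finite diagonal.*

1. *There is a vector bundle $F$ on $\mathcal X$ such that $\pi_*\mathcal Hom(F,-)$ is an equivalence $\operatorname{Qcoh}(\mathcal X)\simeq \operatorname{Qcoh}(X,\pi_*\mathcal End\,F)$.*
2. *$\mathcal X$ has the resolution property, and $\mathcal X\cong[Y/\mathrm{GL}_n]$ with $Y$ quasi-affine.*
3. $\operatorname{Br}(\mathcal X)=\operatorname{Br}'(\mathcal X)$.

**Corollary.** *Let $\mathcal X$ be a separated Deligne–Mumford stack of finite type over a field, with coarse space $X$. Suppose that either $X$ is quasi-projective, or $\mathcal X$ is smooth and $X$ is a scheme. Then $\mathcal X$ is a global quotient stack with the resolution property.*

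Indeed, $\mathcal X\to X$ is proper and quasi-finite. In the second case $X$ is separated, normal and $\mathbb Q$-factorial, so it has an ample family of line bundles [BS, Proposition 1.3].

### Morita theory

A *Morita stack* on $X$ is a stack of categories that is Zariski locally the category of quasi-coherent modules over a coherent algebra. A perfect complex in it is *positive* if its class in $K_0$ of each stalk is the class of a progenerator. For twisted sheaves this means positive rank. Precise definitions are in §2.

**Theorem C.** *Let $X$ be a noetherian scheme of finite dimension with the resolution property. A Morita stack on $X$ is equivalent to $\operatorname{Qcoh}(-,\mathcal A)$ for a coherent $\mathcal O_X$-algebra $\mathcal A$ if and only if it has a positive perfect complex on $X$.*

We do not treat algebraic spaces $X$, and we do not decide whether every separated noetherian scheme has the resolution property. By Theorem A, a separated noetherian scheme with $\operatorname{Br}\neq\operatorname{Br}'$ would also be a counterexample to the resolution property.

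### The method

Suppose we have progenerators on an open set $U$ and on an affine open set $W$. Let $F$ be the one on $U$, and put $V=U\cap W$. We build a progenerator on $U\cup W$ in four steps.

1. On $V$ we find $K$ such that $F\oplus K$ has a self-extension which extends to $W$.
2. Using $K$-theory, we extend $K$ to $U$, at the cost of adding copies of $F$.
3. We make the proportion of added copies small. Since $F\oplus K$ contains $F$ anyway, a multiple of $F\oplus K$ then extends to $U$ exactly.
4. The self-extension has poles along $U\setminus V$. We clear them by tensoring with a Koszul complex.

Several ingredients are borrowed. Step 1 uses a form of Thomason's trick of adding a shift to kill a $K_0$-obstruction. Lemma 3.1 uses the affine bundle of Jouanolou and Thomason, and is close to the use of Schäppi's theorem in [BHM]. The finite flat cover in Proposition 5.5 is Gabber's device. Rational $K$-theory was used on a union of two affine schemes by Hoobler and Gabber [Ga]. We do not use Gabber's theorems themselves.

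## 2. Morita stacks

Modules are right modules. A *vector bundle* is always a locally free $\mathcal O$-module of finite rank.

In §§2–4, $X$ is a connected noetherian scheme of dimension $d<\infty$ with the resolution property. Its diagonal is affine [To, Proposition 1.3], so the inclusion of an affine open subset is an affine morphism.

A *Morita stack* is a Zariski stack $\mathcal C$ of $\mathcal O_X$-linear categories which is locally $\mathcal O_X$-linearly equivalent to $U\mapsto\operatorname{Qcoh}(U,\mathcal A)$, for a locally defined coherent algebra $\mathcal A$. An object $E\in\mathcal C(U)$ is a *$\mathcal C$-bundle* if it is locally a direct summand of some $\mathcal A^n$. It is a *progenerator* if moreover $\mathcal A$ is locally a direct summand of some $E^n$.

By classical Morita theory these notions do not depend on the local algebras. The same holds for the coherent sheaves $\mathcal Hom(E,E')$ and for tensor products with quasi-coherent $\mathcal O$-modules. A progenerator $F$ on $U$ identifies $\mathcal C|_U$ with $\operatorname{Qcoh}(-,\mathcal End\,F)$, through $\mathcal Hom(F,-)$. So Theorem C concerns the existence of a progenerator on $X$.

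A complex in $\mathcal C(U)$ is *perfect* if it is locally quasi-isomorphic to a bounded complex of $\mathcal C$-bundles. It has *amplitude* $[a,b]$ if these complexes can be taken in degrees $a,\dots,b$. When $U$ has a progenerator, $K_0(U)$ denotes the Grothendieck group of perfect complexes in the derived category $D(U)$ of $\mathcal C(U)$.

A perfect complex $P$ has a class $[P]_x\in K_0(\mathcal A_x)$ at each point $x$. For $\kappa\in K_0(\mathcal A_x)$, write $\kappa\ge0$ if it is the class of a projective module, and $\kappa>0$ if it is the class of a progenerator. A complex or a class on $U$ is *positive* if it is $>0$ at every point.

For a finite-dimensional module $S$ over $\mathcal A\otimes k(x)$, define a homomorphism $\chi(-,S)$ on $K_0(\mathcal A_x)$ by
$$\chi([E],S)=\dim_{k(x)}\operatorname{Hom}(E,S).$$
The ring $\mathcal A_x$ is semilocal, and its radical contains $\mathfrak m_x\mathcal A_x$. A surjection between the semisimple quotients of two finitely generated projective modules lifts to a split surjection. This gives the following facts.

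- We have $\kappa=0$, $\kappa\geq0$ or $\kappa>0$ exactly when $\chi(\kappa,S)$ is respectively zero, non-negative or positive for all $S\ne0$.
- If $[E]_x-[E']_x\ge0$, then $E'_x$ is a direct summand of $E_x$.
- A positive $\mathcal C$-bundle is a progenerator.

We need three standard lemmas. In each, $U$ is an open set with a progenerator, so that $\mathcal C|_U=\operatorname{Qcoh}(-,\mathcal A)$.

**Lemma 2.1** (Thomason–Neeman). *Let $V\subset U$ be open and let $Q_V$ be perfect on $V$. If $\kappa\in K_0(U)$ restricts to $[Q_V]$, then $Q_V$ extends to a perfect complex on $U$ of class $\kappa$.*

*Proof.* Restriction $D(U)\to D(V)$ has a fully faithful right adjoint. So it is the Verdier quotient by the subcategory $D_Z(U)$ of complexes supported on $Z=U\setminus V$.

By [Ro, Theorem 6.8] and adjunction, $D(U)$ and $D_Z(U)$ are generated by compact objects $\mathcal A\otimes P$. Here $P$ is a perfect complex of $\mathcal O_U$-modules, supported on $Z$ in the second case. Perfect complexes are compact, so the compact objects are exactly the perfect ones.

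By [Ne, Theorem 2.1], $\operatorname{Perf}(U)/\operatorname{Perf}_Z(U)$ is a dense full triangulated subcategory of $\operatorname{Perf}(V)$. By [Th, §2], such a subcategory contains every object whose class comes from its $K_0$, and its $K_0$ injects into $K_0(V)$. Hence $Q_V$ extends to a perfect complex $Q$, and $\kappa-[Q]=[T]$ for some $T\in\operatorname{Perf}_Z(U)$. Take $Q\oplus T$. ∎

**Lemma 2.2.** *Let $p,\kappa\in K_0(U)$, with $p$ positive. For $n\gg0$ the class $np-\kappa$ is positive. If $U$ is affine, then for $n\gg0$ it is the class of a $\mathcal C$-bundle.*

*Proof.* Near any point, $p=[G]$ for a progenerator $G$, and $\kappa=[E]-[E']$ with $E$ a direct summand of a power of $G$. The first claim follows by quasi-compactness.

Let $U$ be affine, and take $n$ so large that $np-\kappa-d[\mathcal A]$ is positive. Write $np-\kappa=[P]-k[\mathcal A]$ with $P$ a $\mathcal C$-bundle. Every stalk of $P$ has a free summand of rank $k+d$.

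Serre's splitting theorem for finite algebras [Ba, Chapter IV, §2] says that a finitely generated projective module whose stalks all have free summands of rank greater than $d$ has a free summand of rank one. Applying it $k$ times gives $P\cong\mathcal A^k\oplus P'$. So $np-\kappa=[P']$. ∎

**Lemma 2.3.** *Let $U$ be affine. Let $E,E'$ be $\mathcal C$-bundles such that $E'_x$ is a quotient of $E_x$ for all $x\in U$. Then there is a surjection $E^{d+1}\to E'$.*

*Proof.* Let $\mathfrak p_1,\dots,\mathfrak p_s$ be pairwise incomparable primes of $\mathcal O(U)$. Choose $\varphi_i:E\to E'$ surjective at $\mathfrak p_i$, and choose $r_i\in\bigcap_{j\ne i}\mathfrak p_j\setminus\mathfrak p_i$. By Nakayama's lemma, $\sum r_i\varphi_i$ is surjective at every $\mathfrak p_i$.

Apply this repeatedly to the generic points of the support of the cokernel of the maps already chosen. The dimension of that support drops each time. ∎

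## 3. Clearing poles

Let $W'\subset X$ be a non-empty affine open set, and let $I$ be the ideal of its reduced complement. Choose a vector bundle $B$ and a map $\sigma:B\to\mathcal O_X$ with image $I$. Put
$$S_n=\operatorname{Sym}^n(B^\vee).$$
The section $\sigma^n$ of $S_n$ vanishes nowhere on $W'$, and its local coordinates lie in $I^n$.

**Lemma 3.1.** *Let $U\subset X$ be open and put $U'=U\cap W'$.*

*(a) Let $Q$ be a bounded complex of quasi-coherent $\mathcal O_U$-modules, and let $u\in H^i(U',Q)$. For $n\gg0$, the class $u\otimes\sigma^n$ extends to a class in $H^i(U,Q\otimes S_n)$.*

*(b) Let $\mathcal H$ be a coherent sheaf on $U$, and let $\varphi\in H^0(U',\mathcal H)$. There is a map $\theta:M\to M'$ between bundles of the form $S_l^\vee$ such that $\theta$ is surjective on $W'$, $\operatorname{rk}M\le2\operatorname{rk}M'$, and $\varphi\otimes\theta$ extends to a section of $\mathcal H\otimes\mathcal Hom(M,M')$ on $U$.*

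*Proof.* (a) The colimit of the $S_n$ under multiplication by $\sigma$ is the flat algebra $\operatorname{Sym}(B^\vee)/(\sigma-1)$. Its relative spectrum $J$ lies over $W'$, so $J\times_XU=J\times_XU'$. Cohomology on noetherian schemes commutes with filtered colimits. Hence the restriction map
$$\varinjlim_n H^i(U,Q\otimes S_n)\longrightarrow\varinjlim_n H^i(U',Q\otimes S_n)$$
is bijective, because both sides compute the cohomology of the pullback of $Q$ to $J\times_XU$.

(b) By (a), some $\varphi\otimes\sigma^n$ extends. For each $m$, multiplication gives a map $S_n\to\mathcal Hom(S_{n+m}^\vee,S_m^\vee)$. Let $\theta$ be the image of $\sigma^n$. Then $\varphi\otimes\theta$ extends.

On $W'$ the section $\sigma$ is locally part of a basis of $B^\vee$, so $\theta$ is surjective there. Finally, $\operatorname{rk}S_{n+m}/\operatorname{rk}S_m\to1$ as $m\to\infty$. ∎

The bound $2$ in (b) does not depend on the order of the poles of $\varphi$. This is what makes Step 3 work.

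Call a non-empty affine open set $W$ *small* if every coherent sheaf on $X$ is a quotient of a vector bundle whose restriction to $W$ is free.

**Lemma 3.2.** *The small open sets form a basis of the topology of $X$.*

*Proof.* Cover $X$ by finitely many affine open sets $W_i'$, with bundles $B_i$ as above. Apply Lemma 3.1(a) to generators of a coherent sheaf on each $W'_i$. This shows that the sheaf is a quotient of a finite sum of bundles $(\operatorname{Sym}^nB_i^\vee)^\vee$. So every non-empty affine open set on which all the $B_i$ are free is small. ∎

## 4. The gluing theorem

**Theorem 4.1.** *Let $\mathcal C$ be a Morita stack on $X$. Let $U\subset X$ be open, let $W\subset X$ be small, and put $V=U\cap W$. Suppose that $U$ and $W$ have progenerators. Suppose also that $p_U\in K_0(U)$ and $p_W\in K_0(W)$ are positive classes with the same image in $K_0(V)$, and write $p_x$ for their value at $x\in U\cup W$.*

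*Then there are an integer $n\geq1$ and a progenerator $E$ on $U\cup W$ with $[E]_x=np_x$ for all $x$.*

If $U$ is empty, this is Lemma 2.2. So assume $U\neq\emptyset$, and fix a progenerator $F$ on $U$.

Call a vector bundle on $X$ *good* if it is free on $W$. Good bundles are closed under sums, duals, tensor products and symmetric powers. Every coherent sheaf on $U$ is a quotient of a good bundle. In §3 we always take $B$ good, so the bundles supplied by Lemma 3.1 are good.

### Step 1. A self-extension that extends to $W$

**Proposition 4.2.** *There are a $\mathcal C$-bundle $A_0$ on $V$ with $F|_V$ as a direct summand, a $\mathcal C$-bundle $G_0$ on $W$, and an exact sequence*
$$0\to A_0\to G_0|_V\to A_0\to0.$$

*Proof.* Let $\mathcal P$ be the class of restrictions to $V$ of $\mathcal C$-bundles on $W$. Let $\mathcal L$ be the class of $\mathcal C$-bundles on $V$ that have a finite left resolution by objects of $\mathcal P$. Define $\mathcal R$ in the same way with right resolutions. The differentials need only be defined on $V$.

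*Claim 1. Let $H\to H''$ be a surjection of $\mathcal C$-bundles on $V$, with $H''\in\mathcal L$. There is a surjection $P\to H''$, with $P\in\mathcal P$ and kernel in $\mathcal L$, which lifts to $H$.*

Let $P_\bullet$ be a finite resolution of $H''$ by objects of $\mathcal P$, with augmentation $\varphi$. Write $V=W_{g_1}\cup\dots\cup W_{g_r}$ with $g_i\in\mathcal O(W)$. The map $\varphi$ lifts to $H$ on each affine set $W_{g_i}$. So $g_i^n\varphi$ lifts on $V$ for $n\gg0$.

The Koszul complex of $g_1^n,\dots,g_r^n$ gives a resolution $\Lambda^r\mathcal O_V^r\to\dots\to\Lambda^1\mathcal O_V^r$ of $\mathcal O_V$. Its tensor product with $P_\bullet$ is a finite resolution of $H''$ by objects of $\mathcal P$. The new augmentation is $(g_i^n\varphi)_i$, which lifts.

*Claim 2. Let $0\to H'\to H\to H''\to0$ be an exact sequence of $\mathcal C$-bundles on $V$. If two terms lie in $\mathcal L$, so does the third.*

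Suppose $H',H''\in\mathcal L$. We use induction on the number of terms in a resolution of $H'$, the case $H'=0$ being trivial. Let $P'\to H'$ be the augmentation, and take $P\to H''$ from Claim 1. We get a surjection $P'\oplus P\to H$. Its kernel is an extension of $\ker(P\to H'')$ by $\ker(P'\to H')$, so it lies in $\mathcal L$ by induction. Thus $H\in\mathcal L$.

Suppose $H',H\in\mathcal L$. Choose a surjection $P\to H$ with $P\in\mathcal P$ and kernel in $\mathcal L$. The kernel of $P\to H''$ is an extension of $H'$ by that kernel. So it lies in $\mathcal L$, and $H''\in\mathcal L$.

Suppose $H,H''\in\mathcal L$, and take $P\to H''$ from Claim 1. Then $H\times_{H''}P\cong H'\oplus P$ is an extension of $H$ by $\ker(P\to H'')$. It lies in $\mathcal L$ by the first case, and $H'\in\mathcal L$ by the second. This proves Claim 2.

Dualizing over the algebra of a progenerator on $W$ shows that Claim 2 also holds for $\mathcal R$.

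Since $V$ is open in the affine scheme $W$, there is an exact sequence $0\to F'\to P\to F|_V\to0$ with $P\in\mathcal P$. The class of $H=F|_V\oplus F'$ is $[P]$, which comes from $K_0(W)$. By Lemma 2.1 applied on $W$, the bundle $H$ is quasi-isomorphic to a bounded complex $C$ with terms in $\mathcal P$.

All cycles and boundaries of $C$ are $\mathcal C$-bundles. Apply Claim 2 repeatedly, starting from both ends of $C$. We find that the cycles and boundaries in degree $0$ lie in $\mathcal L\cap\mathcal R$. Hence $H\in\mathcal L\cap\mathcal R$.

Splice a left and a right resolution of $H$. The result is a bounded exact complex $P^\bullet$ with terms in $\mathcal P$, and $H$ is one of its cycle objects $Z^i$. Sum the sequences $0\to Z^i\to P^i\to Z^{i+1}\to0$ over all $i$, and put $A_0=\bigoplus_i Z^i$. ∎

### Step 2. Extending to $U$ after adding copies of $F$

In Steps 2 and 3, $K$ is a $\mathcal C$-bundle on $V$, and $Q$ is a perfect complex on $U$ with $Q|_V\cong K$.

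**Proposition 4.3.** *There are an integer $k\ge0$ and a $\mathcal C$-bundle $E$ on $U$ such that $E|_V\cong K\oplus F^k|_V$ and $[E]_x=[Q]_x+k[F]_x$ for all $x\in U$.*

*Proof.* Identify $\mathcal C|_U$ with modules over $\mathcal A=\mathcal End\,F$, so that $F=\mathcal A$. Call a perfect complex $Q'$ on $U$ an *$i$-model* if, for some $k\geq0$,
$$Q'|_V\cong K\oplus\mathcal A^k[-i],\qquad [Q']_x=[Q]_x+(-1)^ik[\mathcal A]_x\quad\text{for all }x\in U.$$
The complex $Q$ is an $i$-model for every $i$.

*Claim. If there is an $i$-model $Q'$ of amplitude $[a,i]$, with $a\le0<i$, then there is an $(i-1)$-model of amplitude $[a,i-1]$.*

For a vector bundle $M$, morphisms $\mathcal A\otimes M[-i]\to Q'$ correspond to classes in $H^i(U,M^\vee\otimes Q')$. Represent $Q'$ by a complex that vanishes above degree $i$. Mapping to its top term, we find a good bundle $M$ and a morphism
$$\psi_1:\mathcal A\otimes M[-i]\to Q'$$
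that is surjective on the cohomology sheaf in degree $i$.

The inclusion $j:V\to U$ is affine. So the $K$-component of $\psi_1|_V$ is a class in
$$H^i(V,M^\vee\otimes K)=\operatorname{Ext}^i_{\mathcal O_U}(M,j_*K).$$
Since $i>0$, this class dies after pullback along some surjection onto $M|_U$ from a quasi-coherent sheaf. We can take that sheaf to be coherent, and then to be a good bundle. Replacing $M$, we may assume that the $K$-component of $\psi_1|_V$ is zero. Adding free summands, we may also assume $\operatorname{rk}M\ge k$.

Apply Lemma 3.1(a), with $W'=W$, to the inclusion $\mathcal A^k[-i]\to Q'|_V$. It gives a morphism
$$\psi_2:\mathcal A^k\otimes S_n^\vee[-i]\to Q'$$
on $U$ that restricts to $(0,\mathrm{id}\otimes\sigma^n)$ on $V$. Let $Z$ be the kernel of $\sigma^n:S_n^\vee\to\mathcal O$ on $W$. Then $Z\oplus\mathcal O_W$ is free. Hence $M|_W\oplus Z^k$ is free, of rank
$$k'=\operatorname{rk}M+k\operatorname{rk}S_n-k.$$

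Let $Q''$ be the cone of $(\psi_1,\psi_2)$. It has amplitude $[a,i]$ and no cohomology in degree $i$, so it has amplitude $[a,i-1]$.

On $V$, the morphism $(\psi_1,\psi_2)$ has zero $K$-component. Its other component is the shift of a split surjection onto $\mathcal A^k$, with kernel isomorphic to $\mathcal A\otimes(M\oplus Z^k)$. Therefore $Q''|_V\cong K\oplus\mathcal A^{k'}[1-i]$. Finally,
$$[Q'']_x=[Q']_x-(-1)^i(k+k')[\mathcal A]_x=[Q]_x+(-1)^{i-1}k'[\mathcal A]_x.$$
This proves the claim.

Iterating the claim gives a $0$-model $Q_1$ of amplitude $[a,0]$. Its dual $R\mathcal Hom_{\mathcal A}(Q_1,\mathcal A)$ is perfect over $\mathcal A^{\rm op}$, has amplitude $[0,-a]$, and is locally projective on $V$. Apply the claim repeatedly to this dual, with lower bound $0$. We obtain a $0$-model of the dual with amplitude $[0,0]$. Dualizing back gives $E$. ∎

### Step 3. Diluting the added copies

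**Proposition 4.4.** *Suppose that $[Q]_x\ge0$ for all $x\in U$. Then there are an integer $a\ge1$ and a $\mathcal C$-bundle $A$ on $U$ such that*
$$A|_V\cong(K\oplus F|_V)^a,\qquad [A]_x=a\,([Q]_x+[F]_x)\quad\text{for all }x\in U.$$

*Proof.* Say that a $\mathcal C$-bundle $E$ on $U$ has *type* $(a,b)$, with $a\geq1$ and $b\geq0$, if
$$E|_V\cong K^a\oplus F^b|_V,\qquad [E]_x=a[Q]_x+b[F]_x\quad\text{for all }x\in U.$$
Proposition 4.3 gives a bundle of type $(1,k)$. It suffices to find one with $b\le a$, since we can then take $A=E\oplus F^{a-b}$.

Fix an affine open cover $W_1,\dots,W_m$ of $U$. Put $t=m(d+1)$ and $c=2(t+1)$. We show how to multiply the ratio $b/a$ by a factor of at most $1-1/c$. Since $c$ does not depend on $E$, iteration then finishes the proof.

Let $E$ have type $(a,b)$. Because $[Q]_x\ge0$, the module $F_x^b$ is a quotient of $E_x$ for every $x\in U$. By Lemma 2.3, on each $W_i$ there are $d+1$ jointly surjective maps $E\to F^b$. List all these maps as $\varphi_1,\dots,\varphi_t$. Let $\varphi_0:E\to F^b$ be the projection, defined on $V=U\cap W$.

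Apply Lemma 3.1(b) to each $\varphi_s$, taking $W'=W$ for $s=0$ and the relevant $W_i$ otherwise. We obtain maps of good bundles $\theta_s:M_s\to M'_s$ such that $\varphi_s\otimes\theta_s$ extends to $U$. Tensor each $\theta_s$ with the targets of all the others. Then all the $\theta_s$ have the same target $M'$, of rank $w'$ say, and $w'\le\operatorname{rk}M_s\le2w'$.

Put $M=\bigoplus_s M_s$ and $w=\operatorname{rk}M$, so that $w\le cw'$. The extensions of the $\varphi_s\otimes\theta_s$ define a map
$$\Phi:E\otimes M\to F^b\otimes M'$$
on $U$. It is surjective on each $W_i$. So $E'=\ker\Phi$ is a $\mathcal C$-bundle, and
$$[E']_x=aw[Q]_x+b(w-w')[F]_x.$$

On $V$, the component $\varphi_0\otimes\theta_0$ is already split surjective, because $\theta_0$ splits on the affine scheme $W$. Hence, on $V$,
$$E'\cong\ker(\varphi_0\otimes\theta_0)\oplus\bigoplus_{s\geq1}E\otimes M_s\cong(K^a\otimes M)\oplus\Big(F^b\otimes\big(\ker\theta_0\oplus M_1\oplus\dots\oplus M_t\big)\Big).$$
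On $W$, the bundle $\ker\theta_0\oplus\mathcal O^{w'}$ is free, each $M_s$ is free, and $\operatorname{rk}M_1\geq w'$. So $\ker\theta_0\oplus M_1\oplus\dots\oplus M_t$ is free of rank $w-w'$.

Thus $E'$ has type $(aw,\,b(w-w'))$, and $(w-w')/w\le1-1/c$. ∎

### Step 4. The Koszul construction

**Proposition 4.5.** *Let $A$ be a $\mathcal C$-bundle on $U$, and let $G$ be a $\mathcal C$-bundle on $W$. Suppose there is an exact sequence*
$$0\to A|_V\to G|_V\to A|_V\to0.$$
*Then there are an integer $e\geq1$ and a $\mathcal C$-bundle $E$ on $U\cup W$ with $[E]_x=2e[A]_x$ for $x\in U$ and $[E]_x=e[G]_x$ for $x\in W$.*

*Proof.* We use the notation of §3 with $W'=W$. Let $\xi\in H^1(V,\mathcal End\,A)$ be the class of the given extension. By Lemma 3.1(a), some $\xi\otimes\sigma^n$ extends to $U$. With $S=S_n$, this gives a locally split exact sequence
$$0\to A\otimes S\to\widetilde A\to A\to0$$
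on $U$. Choose $\lambda:S|_W\to\mathcal O_W$ with $\lambda(\sigma^n)=1$. The pushout of $\widetilde A|_V$ along $\lambda$ is $G|_V$.

By Lemma 3.1(a) again, some $\lambda\otimes\sigma^m$ extends to a map $\mu_0:S\to S_m$ on $X$. The map $\Lambda^2\mu_0$ vanishes on $W$, so it is killed by a power $I^l$. Put
$$T=S_{m+l},\qquad\mu=\sigma^l\mu_0:S\to T.$$
Multiplication by $\sigma^l$ has matrix entries in $I^l$, so $\Lambda^2\mu=0$ on all of $X$. On $W$ we have $\mu(s)=\lambda(s)\tau$, where $\tau=\sigma^{m+l}$ vanishes nowhere on $W$.

Let $D=\mathcal O_X\oplus S$ be the commutative algebra in which $S$ is an ideal of square zero. We use two $D$-modules.

- The exterior algebra $N=\Lambda^\bullet T$, on which $s\in S$ acts by $\mu(s)\wedge-$. This is an action because $\Lambda^2\mu=0$.
- The object $\widetilde A$, on which $s$ acts by $\widetilde A\to A\xrightarrow{\otimes s}A\otimes S\subset\widetilde A$. A local splitting of the extension identifies $\widetilde A$ with $A\otimes D$.

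Put $E_U=\widetilde A\otimes_DN$. Locally on $U$ it is isomorphic to $A\otimes N$, so it is a $\mathcal C$-bundle.

On $W$, the algebra $D$ acts on $N$ through the surjection
$$D\to\mathcal O[\varepsilon]/(\varepsilon^2),\qquad s\mapsto\lambda(s)\varepsilon,$$
where $\varepsilon$ acts by $\tau\wedge-$. Write $T|_W=\mathcal O\tau\oplus T_0$ and put $N_0=\Lambda^\bullet T_0$. Then $N|_W\cong\mathcal O[\varepsilon]/(\varepsilon^2)\otimes N_0$. Therefore
$$E_U|_V\cong\big(\widetilde A|_V\otimes_D\mathcal O[\varepsilon]/(\varepsilon^2)\big)\otimes N_0\cong G|_V\otimes N_0.$$
So $E_U$ glues with the $\mathcal C$-bundle $G\otimes N_0$ on $W$. Take $e=\operatorname{rk}N_0$, and note that $\operatorname{rk}N=2e$. ∎

### Proof of Theorem 4.1

Take $A_0$ and $G_0$ from Proposition 4.2. By Lemma 2.2, choose $n\geq1$ such that $np_U-[F]$ is positive and $np_W-[G_0]=[G_1]$ for a $\mathcal C$-bundle $G_1$ on $W$. Put
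$$A_1=A_0^2\oplus G_1|_V,\qquad G=G_0^2\oplus G_1^2.$$
There is an exact sequence $0\to A_1\to G|_V\to A_1\to0$, and $[G]=2np_W$. Since $2[A_0]=[G_0|_V]$, we also have $[A_1]=np_W|_V=np_U|_V$.

Write $A_1=K\oplus F|_V$. By Lemma 2.1, $K$ extends to a perfect complex $Q$ on $U$ of class $np_U-[F]$. Proposition 4.4 gives a $\mathcal C$-bundle $A$ on $U$ with $A|_V\cong A_1^a$ and $[A]_x=anp_x$.

Apply Proposition 4.5 to $A$ and $G^a$. The resulting $\mathcal C$-bundle has class $2ean\,p_x$ at every point $x$ of $U\cup W$. It is positive, hence a progenerator. ∎

### Proof of Theorem C

A progenerator is a positive perfect complex. Conversely, let $P$ be a positive perfect complex. We may assume that $X$ is connected. By Lemma 3.2, $X$ is covered by small open sets $W_1,\dots,W_r$ that have progenerators.

Apply Theorem 4.1 successively to $U=W_1\cup\dots\cup W_{i-1}$ and $W=W_i$, with the classes $[P|_U]$ and $[P|_W]$. This produces a progenerator on $X$. ∎

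## 5. Stacks

Let $\pi:\mathcal X\to X$ be as in Theorem B. To apply Theorem 4.1 we need progenerators Zariski locally on $X$, and positive classes that agree on overlaps. The classes will be canonical idempotents in rational $K$-theory.

For a scheme $X'$ over $X$, a *cover* of $\mathcal X_{X'}$ is a finite locally free morphism $q:Y\to\mathcal X_{X'}$ of constant positive degree, where $Y$ is a scheme finite over $X'$.

**Lemma 5.1.** *Covers exist étale locally on $X$. Every fibre $\mathcal X_x$ has a cover.*

*Proof.* We may assume that $X$ is affine. Since the diagonal is quasi-finite, there is a quasi-finite flat surjection $Y\to\mathcal X$ with $Y$ affine [Ry, Theorem 7.1]. Then $Y\to X$ is quasi-finite and separated.

Over an étale neighbourhood $(X',x')$ of $x$, we have $Y_{X'}=Y_1\sqcup Y_2$, where $Y_1$ is finite over $X'$ and $Y_2$ has no point over $x'$ [EGA, §18.12]. The map $Y_1\to\mathcal X_{X'}$ is flat. It is finite because $\pi$ has finite diagonal. Its image is open and contains the fibre over $x'$. Since $\pi$ is proper, it becomes surjective after shrinking $X'$. Taking disjoint copies of the components of $Y_1$ over each connected component of $\mathcal X_{X'}$ makes the degree constant.

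The fibre of this cover over $x'$ is a cover of $\mathcal X_x$. ∎

For a coherent sheaf $S$ on a fibre $\mathcal X_x$, choose a cover $q:Y\to\mathcal X_x$ and put
$$\ell(S)=\frac{\dim_{k(x)}\Gamma(Y,q^*S)}{\deg q}.$$
Comparing two covers with their fibre product shows that $\ell$ does not depend on $q$. It is additive in exact sequences and positive on non-zero sheaves. For a vector bundle $E$ of constant rank, $\ell(E\otimes S)=\operatorname{rk}(E)\,\ell(S)$.

Call a vector bundle $F$ on $\mathcal X_{X'}$ *uniform* if it satisfies two conditions.

- **(i)** The functor $\pi_*(F^\vee\otimes-)$ is exact on quasi-coherent sheaves.
- **(ii)** For some integer $r\geq1$, we have $h^0(F^\vee\otimes S)=r\,\ell(S)$ for all coherent sheaves $S$ on all fibres.

Condition (i) is Zariski local on $X'$. If $q$ is a cover, then $(q_*\mathcal O_Y)^\vee$ is uniform, by the projection formula.

A uniform bundle has constant rank $r$. Indeed, let $q$ be a cover of a fibre. Computing $h^0(F^\vee\otimes q_*\mathcal O_Y\otimes S)$ by (ii) and by the projection formula gives $\ell(F^\vee\otimes S)=r\,\ell(S)$ for all $S$.

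For $U\subset X$ open, put $\mathcal C(U)=\operatorname{Qcoh}(\mathcal X_U)$.

**Lemma 5.2.** *If $F$ is uniform on $\mathcal X_U$, then $\mathcal C|_U$ is a Morita stack with progenerator $F$. The $\mathcal C$-bundles are the vector bundles satisfying* (i).

*Proof.* The algebra $\mathcal A=\pi_*\mathcal End\,F$ is coherent because $\pi$ is proper. Suppose that $U$ is affine. Then $\operatorname{Hom}(F,-)$ is exact and commutes with direct sums.

A non-zero quasi-coherent sheaf has a non-zero coherent subsheaf. That subsheaf has a non-zero quotient $S$ on a closed fibre, and $\operatorname{Hom}(F,S)\ne0$ by (ii). So $\operatorname{Hom}(F,-)$ kills no non-zero object.

Thus $F$ is a compact projective generator, and $\operatorname{Hom}(F,-)$ is an equivalence onto $\mathcal A(U)$-modules. These equivalences are compatible with restriction. The finitely generated projective objects are the direct summands of the $F^n$, which gives the last claim. ∎

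Under this equivalence, coherent sheaves on $\mathcal X_x$ correspond to finite-dimensional $\mathcal A\otimes k(x)$-modules, and $\chi([E],S)=h^0(E^\vee\otimes S)$.

Every coherent sheaf $H$ on $\mathcal X_U$ is a quotient of $F\otimes\pi^*\pi_*(F^\vee\otimes H)$. Since $U$ has the resolution property, we obtain:

$$\text{every coherent sheaf on }\mathcal X_U\text{ is a quotient of }F\otimes\pi^*M\text{ for some vector bundle }M\text{ on }U.\tag{5.1}$$

Hence every perfect complex in the sense of §2 is represented by a bounded complex of $\mathcal C$-bundles, and $K_0(U)$ is the Grothendieck group of $\mathcal C$-bundles. Condition (i) is preserved by tensoring with any vector bundle. So the tensor product makes $K_0(U)$ a commutative ring, possibly without unit.

**Lemma 5.3.** *Suppose that $\mathcal X_U$ has a uniform bundle. Then there is a unique idempotent $\rho_U\in K_0(U)\otimes\mathbb Q$ such that $\chi(\rho_U,S)=\ell(S)$ for all coherent sheaves $S$ on fibres over $U$.*

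*Proof.* Let $\mathfrak n\subset K_0(U)$ be the set of classes killed by every $\chi(-,S)$. It is an ideal, because $\chi(\kappa\cdot[E],S)=\chi(\kappa,E^\vee\otimes S)$.

We show that every $\kappa\in\mathfrak n$ is nilpotent. The class $\kappa$ vanishes in each $K_0(\mathcal A_x)$, hence on the members of a finite open cover $U_1,\dots,U_m$ of $U$. By Lemma 2.1, $\kappa=[T_i]$ for a bounded complex $T_i$ of $\mathcal C$-bundles that is exact over $U_i$. The complex $T_1\otimes\dots\otimes T_m$ is exact everywhere, so $\kappa^m=0$.

Let $F$ be uniform of rank $r$, and put $e=[F]/r$. Then $\chi(e,S)=\chi(e^2,S)=\ell(S)$ for all $S$. So $e$ is idempotent modulo $\mathfrak n\otimes\mathbb Q$. Idempotents lift uniquely modulo a nil ideal of a commutative ring, and we apply this after adjoining a unit. ∎

**Proposition 5.4.** *If uniform bundles exist Zariski locally on $X$, then $\mathcal X$ has a uniform bundle.*

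*Proof.* We may assume that $X$ is connected. By Lemma 5.2, $\mathcal C$ is a Morita stack. As in the proof of Theorem C, it suffices to treat $U\cup W$, where $W$ is small and both $\mathcal X_U$ and $\mathcal X_W$ have uniform bundles.

By uniqueness in Lemma 5.3, $\rho_U$ and $\rho_W$ agree on $U\cap W$. For a sufficiently divisible $N\geq1$, the classes $N\rho_U$ and $N\rho_W$ therefore lift to integral classes $p_U$ and $p_W$ that agree in $K_0(U\cap W)$. They are positive because $\ell$ is positive.

Theorem 4.1 gives a $\mathcal C$-bundle $E$ on $U\cup W$ with $\chi([E],S)=nN\ell(S)$ for all $S$. This bundle is uniform. ∎

**Proposition 5.5.** *The stack $\mathcal X$ has a uniform bundle.*

*Proof.* By Proposition 5.4 we may work Zariski locally on $X=\operatorname{Spec}R$. By Lemma 5.1 and the local structure of étale morphisms, we may assume that $\mathcal X_{X'}$ has a cover, where $X'\to X$ is surjective and $X'$ is open in $\operatorname{Spec}R[z]/(f)$ for a monic polynomial $f$.

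Let $T$ be the spectrum of the universal splitting algebra of $f$. It is finite and free over $X$, of degree $\delta=(\deg f)!$. The roots of $f$ give maps $T\to\operatorname{Spec}R[z]/(f)$, and the preimages of $X'$ under these maps cover $T$. So $\mathcal X_T$ has covers, and hence uniform bundles, Zariski locally on $T$. Proposition 5.4, applied over the affine scheme $T$, gives a uniform bundle $F_T$ on $\mathcal X_T$. Let $r$ be its rank.

Let $g:\mathcal X_T\to\mathcal X$ be the projection, and put $F=(g_*F_T^\vee)^\vee$. The projection formula gives $F^\vee\otimes H=g_*(F_T^\vee\otimes g^*H)$, so $F$ satisfies (i).

Let $S$ be coherent on $\mathcal X_x$. Then $g^*S$ has a finite filtration whose quotients $S_i$ are coherent sheaves on the fibres over points $t_i\in T$ above $x$. Base changing a cover of $\mathcal X_x$ shows that $\ell(g_*S_i)=[k(t_i):k(x)]\,\ell(S_i)$. Therefore
$$h^0(F^\vee\otimes S)=\sum_i[k(t_i):k(x)]\,r\,\ell(S_i)=r\,\ell(g_*g^*S)=r\delta\,\ell(S).$$
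So $F$ satisfies (ii). ∎

### Proof of Theorem B

Part (1) follows from Proposition 5.5 and Lemma 5.2.

The resolution property follows from (5.1). By the theorem of Totaro [To, Theorem 1.1] and Gross [Gs, Theorem 1.1], a quasi-compact quasi-separated stack with affine stabilizers and the resolution property is $[Y/\mathrm{GL}_n]$ with $Y$ quasi-affine. This proves (2).

For (3) we use the argument of [EHKV, Theorem 3.6]. We may assume that $\mathcal X$ is connected. Let $\alpha\in H^2(\mathcal X,\mathbb G_m)$ be killed by $n$. By the fppf Kummer sequence, $\alpha$ comes from a $\mu_n$-gerbe $\mathcal G\to\mathcal X$. The morphism $\mathcal G\to X$ is again proper and quasi-finite with finite diagonal.

By (2), $\mathcal G$ has a vector bundle on which all stabilizers act faithfully. Its $\mu_n$-weights generate $\mathbb Z/n$. So a suitable tensor product of its weight summands is a non-zero vector bundle $E$ of weight one. The algebra $\mathcal End\,E$ descends to an Azumaya algebra on $\mathcal X$ of class $\alpha$. ∎

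## 6. Proof of Theorem A

**(1)** Write $X=\varprojlim X_i$, with $X_i$ of finite type over $\mathbb Z$ and affine transition maps. For large $i$, the scheme $X_i$ has the resolution property [SP, Tag 0F85]. Every torsion class in $H^2(X,\mathbb G_m)$ comes from a torsion class on such an $X_i$. Apply Theorem B(3) to the identity of $X_i$, and pull the Azumaya algebra back to $X$.

**(2)** A regular noetherian scheme with affine diagonal has an ample family of line bundles [BS, Proposition 1.3], so (1) applies to it. This covers all separated regular noetherian schemes. We reduce the general case to this one.

We may assume that $X$ is integral, with function field $L$. Cover $X$ by finitely many non-empty affine open sets $X_i$. Let $D_i$ be the union of the codimension-one components of $X\setminus X_i$. It is a Cartier divisor, so $X_{ij}=X_i\setminus D_j$ is affine.

The open subset $X_i\cap X_j$ of $X_{ij}$ contains all its points of codimension one. By normality,
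$$X_{ij}=\operatorname{Spec}\mathcal O(X_i\cap X_j)=X_{ji}.$$
In the same way, $X_{ij}\cap X_{ik}=\operatorname{Spec}\mathcal O(X_i\cap X_j\cap X_k)$. These identifications are equalities of subrings of $L$, so they satisfy the cocycle condition.

Glue the $X_i$ along the $X_{ij}$. The result is a regular integral noetherian scheme $\overline X$. Its diagonal is affine, because the $X_{ij}$ are affine. The inclusions $X_i\to\overline X$ define a birational morphism $f:X\to\overline X$.

For every regular integral noetherian scheme $Z$ with function field $L$, the map $H^2(Z,\mathbb G_m)\to\operatorname{Br}(L)$ is injective [Gr, Corollaire 1.8]. Let $\alpha\in H^2(X,\mathbb G_m)$. The classes $\alpha|_{X_i}$ all have the same image in $\operatorname{Br}(L)$. By injectivity and repeated use of the Mayer–Vietoris sequence, they come from a class $\overline\alpha\in H^2(\overline X,\mathbb G_m)$. Injectivity also shows that $\overline\alpha$ is torsion and that $f^*\overline\alpha=\alpha$.

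By (1), $\overline\alpha$ is the class of an Azumaya algebra. Its pullback to $X$ represents $\alpha$. ∎
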